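\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bo}{\mathsf o}
\newcommand{\bb}{\mathsf b}
\newcommand{\bc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dev}{\mathcal D}

\begin{document}

\title[The supremum of $M\setminus L$]{The largest half-line on which the Lagrange and Markov spectra coincide}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the point beyond which the Lagrange spectrum $L$ and the Markov spectrum $M$ are equal. Theorem~\ref{t.A} states that $\sup(M\setminus L)=\nu_F=4.527829538\dots$, the left endpoint of the gap which precedes Hall's ray $[c_F,\infty)$. Theorem~\ref{t.B} gives the exact Hausdorff dimension of $M\setminus L$ near this point: it is the dimension of the set of irrational numbers whose Lagrange value is less than $c_F$.

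The proof constructs a family of periodic continued fractions in which several almost maximal positions constrain each other. This makes them rigid, although the Gauss--Cantor sets involved have dimension well above one half.
\end{abstract}
\maketitle

\section{Introduction}

The best constants in the approximation of irrational numbers by rationals form the \emph{Lagrange spectrum} $L$. The reciprocals of the minima of indefinite binary quadratic forms of discriminant one form the \emph{Markov spectrum} $M$. Perron expressed both sets in terms of continued fractions. For a bi-infinite sequence $\omega=(\omega_i)_{i\in\mathbb Z}$ of positive integers put
$$
\lambda_i(\omega)=[\omega_i;\omega_{i+1},\omega_{i+2},\dots]+[0;\omega_{i-1},\omega_{i-2},\dots],
\qquad m(\omega)=\sup_{i\in\mathbb Z}\lambda_i(\omega).
$$
Then $M$ is the set of finite values of $m(\omega)$, and $L$ is the set of finite values of $\limsup_{i\to\infty}\lambda_i(\omega)$. Both sets are closed, and $L\subset M$. General references are \cite{CF} and \cite{LMMR}.

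The spectra agree at their two ends. Below $3$ this is Markov's theorem. At the other end, Hall \cite{Hall} proved that $L$ contains a half-line, and Freiman \cite{Fr75} found the largest one. Let
\begin{align*}
c_F&=4+[0;3,2,1,1,\overline{3,1,3,1,2,1}]+[0;4,3,2,2,\overline{3,1,3,1,2,1}],\\
\nu_F&=4+[0;3,1,3,1,2,1,1,3,3,\overline{3,1,3,1,2,1}]+[0;3,1,3,1,3,\overline{4,4,4,3,2,3}],
\end{align*}
so that\footnote{A bar denotes infinite repetition. Decimal expansions followed by dots are truncated.} $c_F=4.527829566\dots$ and $\nu_F=4.527829538\dots$. Freiman's theorem says that
\begin{equation}\label{e.Freiman}
[c_F,\infty)\subset L,\qquad M\cap(\nu_F,c_F)=\varnothing,\qquad \nu_F\in L .
\end{equation}

In between, the spectra differ. The first points of $M\setminus L$, near $3.118$, are also due to Freiman \cite{Fr68}, and it is natural to ask how far this set extends. Erazo, Lima, Matheus, Moreira and Vieira \cite{ELMMV} showed that $\inf(M\setminus L)=3$. As for the supremum, Cusick conjectured in 1975 that the spectra coincide above $\sqrt{12}$. Matheus and Moreira \cite{MM} disproved this with points near $3.709$, and the largest examples in the literature, due to Erazo, Jeffreys and Moreira \cite{EJM}, lie near $3.942$. Thus the known bounds are
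$$
3.94<\sup(M\setminus L)\le \nu_F .
$$
Matheus, Moreira, Pollicott and Vytnova \cite{MMPV} proved that $0.537<\dim_H(M\setminus L)<0.797$, and pointed out that progress on the dimension appears to require knowledge of the supremum. Its determination was recently singled out as an open problem by Erazo, Matheus and Moreira \cite{EMM}, who expected points of $M\setminus L$ between $4.521$ and $4.527$. There is little room for such points: Yamada \cite{Y} has shown that $[4.52173315,\,4.52762938]\subset L$.

Our first result, Theorem~\ref{t.A}, solves the problem:
$$
\sup(M\setminus L)=\nu_F .
$$
In other words, $[\nu_F,\infty)$ is the largest half-line on which $L$ and $M$ coincide. We also find that $\nu_F$ is the supremum of the isolated points of $L$.

To state the second result, let
$$
K_t=\{[0;\omega_1,\omega_2,\dots]: m(\omega)\le t\},\qquad D(t)=\dim_H K_t .
$$
Moreira \cite{Mor} proved that $D$ is continuous, and that $D(t)$ is also the dimension of the set of irrationals with Lagrange value less than $t$. Theorem~\ref{t.B} asserts that
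$$
\dim_H\bigl((M\setminus L)\cap(t,\infty)\bigr)=D(c_F)\qquad\text{for } 4.5276\le t<\nu_F .
$$

\begin{remark}
The set $K_{\nu_F}$ contains the Gauss--Cantor set with digits $1,2,3$ and forbidden word $31313$. It is contained in the one with digits $1,2,3,4$ and forbidden words $14,41,24,42$. According to the computations in \cite[\S3.2]{MMPV}, these sets have dimensions close to $0.704$ and $0.709$, which locates $D(c_F)$. We do not use these values.
\end{remark}

The outline of the proof goes back to Freiman \cite{Fr68} and Flahive \cite{Fl}, and was developed in \cite{MM,ELMMV,EJM}. One looks for a non-symmetric periodic sequence $Q$ of odd period with two properties. First, a sequence whose Markov value is very close to $m(Q)$ must contain a long piece of $Q$ (\emph{local uniqueness}). Second, it must then follow $Q$ forever in one direction (\emph{self-replication}).

Near Hall's ray the difficulty is local uniqueness. The available Cantor sets are so large that a change on one side of the origin can usually be compensated by a change on the other side. In particular, we cannot exclude this at the place where the two sides reach the neighbouring copies of the origin. Our period therefore contains six almost maximal positions. Each of them forbids changes of one sign over a long stretch, and they are spaced so that every dangerous place is covered. The scales of the two sides are matched by Kronecker's theorem, an idea used by Jeffreys, Matheus and Moreira \cite{JMM} to produce gaps accumulating at $\nu_F$ (see also \cite{EMM}). Breaking the symmetry with three unequal spacings is borrowed from the constructions near $3$, such as \cite{ELMMV}.

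The article is arranged as follows. In \S\ref{s.sup} we prove Theorem~\ref{t.A}, assuming two numerical statements. In \S\ref{s.dim} we compute the dimension. The numerical statements are proved in \S\ref{s.num}; they require only the evaluation of a few explicit continued fractions. Some remaining questions are listed in \S\ref{s.open}.

\section{The supremum of $M\setminus L$}\label{s.sup}

This section is devoted to the following result.

\begin{theorem}\label{t.A}
We have $\sup(M\setminus L)=\nu_F$. More precisely, $\nu_F$ is the limit of an increasing sequence of isolated points of $L$, each of which is the left endpoint of a gap of $L$ that meets $M$.
\end{theorem}

\subsection{Preliminaries}
We use two standard facts. Every element of $M$ equals $m(\omega)=\lambda_0(\omega)$ for some $\omega$ \cite[Chapter 1, Lemma 6]{CF}, and $L$ is the closure of the set of Markov values of periodic sequences \cite[Chapter 3, Theorem 2]{CF}.

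Write
$$
Z_i(\omega)=[\omega_i;\omega_{i+1},\dots],\qquad Y_i(\omega)=[0;\omega_{i-1},\omega_{i-2},\dots],
$$
so that $\lambda_i=Z_i+Y_i$. The numbers $Z_i-\omega_i$ and $Y_i$ are the \emph{tails} of $\omega$. An asterisk marks position $0$, and the superscript $T$ denotes reversal (about position $0$, for a bi-infinite sequence). Put $\nu=\nu_F$, $\rho=313121$, $\pi=444323$, and
\begin{gather*}
\theta=[0;\overline\rho]=0.26393151\dots,\qquad \theta_+=[0;1,\overline\rho]=0.79118210\dots,\\
\eta=[0;\overline\pi]=0.23605853\dots,\qquad y=[0;3,1,3,1,3,\overline\pi]=0.26384602\dots,\\
x=[0;3,1,3,1,2,1,1,3,3,\overline\rho]=0.26398351\dots.
\end{gather*}
Thus $\nu=4+x+y=\lambda_0(C)$, where
$$
C=\overline{323444}\;31313\;4^*\;313121133\;\overline{313121}.
$$

Call a sequence \emph{regular} if its digits are at most $4$, it contains none of $14,41,24,42$, and every occurrence of $31313$ is preceded and followed by $4$.

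\begin{lemma}\label{l.reg}
Let $\omega$ be regular.
\begin{enumerate}
\item[(a)] All tails exceed $0.232$. Those beginning with $44$ lie in $[0.236055,0.2363]$.
\item[(b)] If $\omega_{i-1}\ne4$ and $\omega_i\le3$, then $Z_i\le 1/\theta$. Hence all tails are at most $\theta_+$, and those beginning with a digit at most $3$ exceed $0.26376$.
\item[(c)] We have $\lambda_i<4.5276$ if $\omega_i\le 3$ and $i$ is not the middle of $31313$. The same bound holds at the marked digit of $44^*4$, $44^*31$, $44^*323$ and their reverses.
\item[(d)] At the middle of $31313$ we have $\lambda_i>4.52786$ if this word extends to $443131344$, and $\lambda_i<4.5278$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since the neighbours of a $4$ are at least $3$, all tails are at least $[0;\overline{4,3}]=0.23205\dots$. The second claim follows.

(b) Compare $\omega_i\omega_{i+1}\dots$ with $\overline\rho$. At the first difference, a larger value of $Z_i$ would require a $4$ after a $1$, or a word $31313$ not preceded by $4$. Applying the bound after a digit $1$ shows that tails are at most $\theta_+$. Finally $1/(3+\theta_+)>0.26376$.

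(c) For a digit at most $3$ we get $\lambda_i\le3+\theta_++[0;1,2+\theta_+]<4.5275$. For the listed $4$'s we get $\lambda_i\le 4+1/4.232+[0;3,2,3.232]<4.5276$.

(d) Here $\lambda_i=3+f(z)+f(z')$, where $f(z)=(3+z)/(4+z)$ and the tails $z,z'$ begin with $4$. A tail beginning with $43$ is less than $1/4.26376<0.234535$. It remains to note that $2f(0.236055)>1.52786$ and $f(0.234535)+f(0.2363)<1.5278$.
\end{proof}

\begin{lemma}\label{l.adm}
Suppose that $m(\omega)<4.528$. Then $\omega$ is regular and contains none of $433$, $334$, $2343$. If $\omega_i=4$, then $Z_{i+1}>3.37$. If $\omega_i=\omega_{i+1}=4$, then $Z_i\le1/\eta$.
\end{lemma}

\begin{proof}
The digits are at most $4$, and a $4$ next to $1$ or $2$ gives $\lambda_i>4+\frac15+\frac13$. Hence Lemma~\ref{l.reg}(a) holds. An occurrence of $31313$ with a neighbour at most $3$ gives $\lambda_i>3+f(0.232)+f(0.25)>4.528$. So $\omega$ is regular. The tails at a $4$ are less than $0.528-0.232=0.296$, which gives $Z_{i+1}>3.37$ and excludes $433$ and $334$. The word $2343$ gives $\lambda_i>4+0.28+0.26$.

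For the last claim compare $\omega_i\omega_{i+1}\dots$ with $\overline\pi$. At the first difference, a larger value of $Z_i$ would require one of the words already excluded, or $444^*32a$ with $a\le2$. The latter gives a value at least $4+0.236055+[0;3,2,2+\theta_+]>4.528$.
\end{proof}

The next statement belongs to Freiman's analysis of his gap \cite{Fr75} (see also \cite{JMM}). We include a proof in \S\ref{ss.unique}.

\begin{proposition}\label{p.unique}
If $m(\omega)=\lambda_0(\omega)=\nu$, then $\omega=C$ or $\omega=C^T$.
\end{proposition}

\subsection{Deviations}
All sequences from now on have digits at most $4$. The \emph{weights} of a sequence $\alpha$ are defined by
$$
w_0=1,\qquad w_i=w_{i-1}\,Y_i(\alpha)/Z_i(\alpha)\quad(i\in\mathbb Z).
$$
Let $q(U)$ be the denominator of $[0;U]$; recall that $q(U)=q(U^T)$. For $i<j$ and $U=\alpha_{i+1}\dots\alpha_{j-1}$ we have
$$
Z_{i+1}\cdots Z_j=q(U)\,(Z_j+[0;U^T]),\qquad (Y_{i+1}\cdots Y_j)^{-1}=q(U)\,(\alpha_i+Y_i+[0;U]).
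$$
Therefore $w_j/w_i\asymp q(U)^{-2}$, and more precisely
\begin{equation}\label{e.weight}
\frac{w_j}{w_i}=\frac{1+O(2^{i-j})}{q(U)^2\,\lambda_i(\alpha)\,\lambda_j(\alpha)} .
\end{equation}

Suppose that $\beta$ agrees with $\alpha$ on $[i_0,j)$ and that $\beta_j\ne\alpha_j$. The relations $Z_i=\alpha_i+1/Z_{i+1}$ and $1/Y_{i+1}=\alpha_i+Y_i$ show that the number
\begin{equation}\label{e.size}
\Delta=(-1)^i\,w_i\,\frac{Z_i(\beta)-Z_i(\alpha)}{Z_i(\beta)+Y_i(\alpha)}
\end{equation}
is the same for all $i\in[i_0,j]$. We call it the \emph{size} of the difference. Tails lie in $[\frac15,\frac56]$, so $|Z_j(\beta)-Z_j(\alpha)|\asymp 1$. It follows that
\begin{equation}\label{e.effect}
|\Delta|\asymp w_j,\qquad |Z_i(\beta)-Z_i(\alpha)|\asymp w_j/w_i ,
\end{equation}
with absolute constants, and that $Z_i(\beta)-Z_i(\alpha)$ has the sign of $(-1)^i\Delta$. By symmetry, if the sequences agree on $[i',i)$ then $|Y_i(\beta)-Y_i(\alpha)|=O(w_i/w_{i'})$.

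\begin{definition}
A \emph{deviation} of $\alpha$ at $j\in\mathbb Z$ is a sequence $\beta$ with $m(\beta)\le\nu$ such that $\beta_i=\alpha_i$ for all $i<j$ and $\beta_j\neq\alpha_j$. It is \emph{positive} or \emph{negative} according to the sign of its size $\Delta$. We write $\Dev^+(\alpha)$ and $\Dev^-(\alpha)$ for the sets of values of $|\Delta|$ over the positive and the negative deviations.
\end{definition}

We need these sets for $C$, for $B=C^T$, and for
\begin{align*}
O&=\overline{323444}\;31313\;4^*\;31313\;\overline{444323}, &
J_1&=\overline{444323}\;4444^*\;\overline{323444},\\
J_2&=\overline{313121}\;3444^*\;\overline{323444}, &
J_3&=\overline{444323}\;4443^*\;\overline{121313}.
\end{align*}
The following proposition is proved in \S\ref{ss.dev}.

\begin{proposition}\label{p.dev}
With $u=10^{-8}$, we have
\begin{align*}
\Dev^+(O)&\subset[5.7u,5.9u]\cup[1800u,3037u]\cup[2,640.2],\\
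\Dev^-(O)&\subset(0,u]\cup[650,\infty),\\
\Dev^+(C)&\subset[2,640.2],\\
\Dev^-(C)&\subset(0,4.1u]\cup[6.6u,1200u]\cup[3030u,3040u]\cup[650,\infty),\\
\Dev^-(B)&\subset(0,u]\cup[0.006,1.964]\cup[643.2,\infty),\\
\Dev^+(J_1)&\subset[1.9,4.4]\cup[645,\infty),\qquad \Dev^-(J_1)\subset(0,0.26],\\
\Dev^+(J_2)&\subset[655,\infty),\qquad \Dev^-(J_2)\subset(0,0.26]\cup[35,638],\\
\Dev^-(J_3)&\subset(0,0.11].
\end{align*}
\end{proposition}

We make no claim about $\Dev^+(B)$ and $\Dev^+(J_3)$. The construction below is designed so that they are not needed.

\subsection{The periodic sequences}
For positive integers $n,n'$ consider the words of odd length
$$
H=31313\;\pi^{n}\;44,\qquad G=313121133\;\rho^{n'}\;34 .
$$
The matrices of the words $\pi$ and $\rho$ have traces $1974$ and $86$, and their leading eigenvalues are $\mu_\pi=987+2\sqrt{243542}$ and $\mu_\rho=43+2\sqrt{462}$. These are units of distinct quadratic fields, so $\log\mu_\pi/\log\mu_\rho$ is irrational. As $n,n'\to\infty$, the quotient $q(HH^T)/q(GH^T)$ is asymptotic to a positive constant times $\mu_\pi^{n}/\mu_\rho^{n'}$. By Kronecker's theorem we may fix a sequence of pairs $(n,n')$, with both entries tending to infinity, along which
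\begin{equation}\label{e.gamma}
q(HH^T)^2/q(GH^T)^2\longrightarrow 0.9965 .
\end{equation}
All limits and all statements ``for large $n$'' refer to this sequence. Put $\eps=q(HH^T)^{-2}$. Then $q(H)^{-2}\asymp q(G)^{-2}\asymp\eps^{1/2}$.

Define three \emph{blocks}
$$
\bo=H^T\,4\,H,\qquad \bc=H^T\,4\,G,\qquad \bb=G^T\,4\,H=\bc^T .
$$
The displayed $4$ is the \emph{centre} of the block, and the blocks $\bb,\bc$ are called \emph{high}. Let $Q$ be the periodic sequence with period
$$
\bc\;\bo^9\;\bb\;\bo^4\;\bc\;\bo^7\;\bb\;\bo^4\;\bc\;\bo^5\;\bb\;\bo^4
$$
and with position $0$ at the centre of the first $\bc$. The period has $39$ blocks, and $Q$ is regular. We study the left half of $Q$ as the right half of $Q^T$. In each of $Q$ and $Q^T$ we number the blocks from left to right, so that block $0$ contains the origin. The high blocks are listed in Table~\ref{tab.blocks}, which also assigns a \emph{radius} to each of them. A block of $Q$ and its mirror image in $Q^T$ have the same radius.

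\begin{table}[ht]
\begin{tabular}{|c|c|cccccc|}
\hline
 & index mod $39$ & 0 & 10 & 15 & 23 & 28 & 34\\
$Q$ & block & $\bc$&$\bb$&$\bc$&$\bb$&$\bc$&$\bb$\\
 & radius & $\infty$ & 10.5 & 7.5 & 7.5 & 5.5 & 5.5\\
\hline
 & index mod $39$ & 0 & 5 & 11 & 16 & 24 & 29\\
$Q^T$ & block & $\bb$&$\bc$&$\bb$&$\bc$&$\bb$&$\bc$\\
 & radius & $\infty$ & 5.5 & 5.5 & 7.5 & 7.5 & 10.5\\
\hline
\end{tabular}
\medskip
\caption{The high blocks. All other blocks are $\bo$.}\label{tab.blocks}
\end{table}

The second position of a block is its \emph{entrance}. Centres and entrances are called \emph{landmarks}. Both landmarks of block $k$ are at positions of the same parity as $k$. If we move the origin to a landmark and let $n\to\infty$, the sequence converges to the \emph{type} of the landmark. The centres of $\bo,\bb,\bc$ have types $O,B,C$. An entrance has type $J_3$ if its block is $\bb$, type $J_2$ if the preceding block is $\bc$, and type $J_1$ otherwise.

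Let $w_j$ and $\tilde w_j$ be the weights of $Q$ and $Q^T$. The \emph{depth} of a position $j\ge0$ in $Q$ is $\log w_j/\log\eps$, and similarly in $Q^T$. By \eqref{e.weight}, the depths of the entrance and of the centre of block $k\geq1$ tend to $k-\frac12$ and $k$.

\begin{lemma}\label{l.ratio}
Fix a landmark of block $k$, where $1\le k\le39$. The quotient of its weight in $Q$ by the weight of the corresponding landmark in $Q^T$ tends to a limit $r$, and the following hold.
\begin{enumerate}
\item[(a)] For an entrance, at least one of the two types is $J_1$.
\item[(b)] If one of the types is $J_3$, then $\frac12\le r\le2$. Otherwise $0.996\le r\le1.001$.
\item[(c)] For the centre of block $5$ we have $r\le0.997$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entrances not of type $J_1$ belong to the blocks $1,10,16,23,29,34$ of $Q$ and to the blocks $6,11,17,24,30,39$ of $Q^T$. These lists are disjoint, which gives (a), and they interlace.

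Apply \eqref{e.weight} between consecutive centres. The word $U$ is $HH^T$ if the entrance between them has type $J_1$, and it is $GH^T$ or its reverse otherwise. By interlacing and \eqref{e.gamma}, the factors $q(U)^{-2}$ contribute $0.9965$ or $1$ to the value of $r$ at a centre, and they contribute $0.9965$ for $k=5$. The values of $\lambda$ at centres tend to $\nu$ for high blocks and to $4+2y$ for the others, and $\nu/(4+2y)<1.00004$. The high blocks of $Q$ and $Q^T$ with indices between $1$ and $38$ also interlace. So these values change $r$ by a factor between $1.00004^{-2}$ and $1.00004^{2}$. This proves (b) and (c) for centres.

If neither entrance has type $J_3$, the words between the entrances and the following centres are equal. Since $\lambda_0(J_1)=4.52734\dots$ and $\lambda_0(J_2)=4.52744\dots$, formula \eqref{e.weight} shows that $r$ is within $0.0002$ of $0.9965$ or $1$. If one type is $J_3$, use instead the words between the preceding centres and the entrances, which are equal, and $\lambda_0(J_3)=3.97\dots$.
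\end{proof}

Put $\ell=\lambda_0(Q)$.

\begin{lemma}\label{l.heights}
We have $\nu-\ell=\eps^{1/2+o(1)}$. If $i$ is the centre of a high block of finite radius $R$, then $\ell-\lambda_i(Q)=\eps^{R+o(1)}$. For large $n$ we have $m(Q)=\ell$.
\end{lemma}

\begin{proof}
On each side, $Q$ first differs from $C$ by a larger digit at an odd position of depth $\frac12+o(1)$. The first claim follows from \eqref{e.effect}.

Move the origin to $i$, and reverse the sequence if necessary so that block $0$ is $\bc$. We compare the result with $Q$. On either side, the first difference is between an $\bo$ and a $\bb$ (read outwards) at some distance of $k$ blocks. It occurs at the entrance, where $\bo$ has the digit $4$ and $\bb$ has the digit $3$. Thus the value at the origin drops by $\eps^{k-1/2+o(1)}$ if $\bb$ replaces $\bo$ and $k$ is even, or if $\bo$ replaces $\bb$ and $k$ is odd.

For the blocks $28$ and $34$ of $Q$, a $\bb$ replaces an $\bo$ on the right at $k=6$. For the blocks $15$ and $23$ this happens at $k=8$. In these four cases there is no difference on the left with $k<11$. For block $10$, an $\bo$ replaces a $\bb$ on the left at $k=11$, and there is no difference on the right with $k<21$. This proves the second claim.

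At the centres of the blocks $\bo$ the values tend to $4+2y<4.5277$. At positions which are not centres they are less than $4.5278$, by Lemma~\ref{l.reg}(c),(d). Since $\ell\to\nu>4.5278$, we get $m(Q)=\ell$.
\end{proof}

A high block forbids changes of one sign within its radius. The precise statement is as follows; it holds for $Q^T$ as well, with the same proof.

\begin{lemma}\label{l.guard}
Fix a radius $R$ and numbers $d<d'$ with $d<\min\{R,70\}$. The following holds for large $n$. Let $i$ be the centre of a high block of $Q$ with index $k$ and radius $R$. Suppose that $m(\omega)\le\ell+\eps^{70}$, that $\omega$ agrees with $Q$ on $[i',j)$ and that $\omega_j\ne Q_j$, where
$$
i'<i<j,\qquad w_j/w_i\ge\eps^{d},\qquad w_i/w_{i'}\le\eps^{d'} .
$$
Then the size $\Delta$ of the difference at $j$ satisfies $(-1)^k\Delta<0$.
\end{lemma}

\begin{proof}
Otherwise \eqref{e.effect} gives $\lambda_i(\omega)-\lambda_i(Q)\ge c\,\eps^d-O(\eps^{d'})$ for an absolute $c>0$. But $\lambda_i(\omega)-\lambda_i(Q)\le\eps^{70}+\ell-\lambda_i(Q)=o(\eps^d)$ by Lemma~\ref{l.heights}.
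\end{proof}

\subsection{Local uniqueness}

\begin{proposition}\label{p.local}
Let $n$ be large, and suppose that $m(\omega)=\lambda_0(\omega)$ and $|m(\omega)-\ell|\le\eps^{70}$. Then, after reversing $\omega$ if necessary, $\omega$ agrees with $Q$ and $\omega^T$ agrees with $Q^T$ at all positions $j\geq0$ of depth at most $69$.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples $\omega$ for arbitrarily large $n$. We pass to subsequences without comment. Since $m(\omega)<\nu$ and $\lambda_0(\omega)\to\nu$, Proposition~\ref{p.unique} allows us to assume that $\omega\to C$.

Let $j>0$ be the first position at which $\omega$ differs from $Q$, and let $\Delta$ be the size of this difference (with $j=\infty$ and $\Delta=0$ if there is none). Define $\tilde\jmath$ and $\tilde\Delta$ in the same way from $\omega^T$ and $Q^T$. Both $j$ and $\tilde\jmath$ tend to infinity, so \eqref{e.size} with $i=0$ gives
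$$
\lambda_0(\omega)-\ell=(\nu+o(1))\,\Delta+(\nu+o(1))\,\tilde\Delta .
$$
One of $j,\tilde\jmath$ has depth at most $69$, while the left side is $O(\eps^{70})$. Hence
\begin{equation}\label{e.cancel}
\Delta/\tilde\Delta\longrightarrow-1,
\end{equation}
and the two depths have a common limit $s\le69$. In every use of Lemma~\ref{l.guard} below, the high block has an index $l$ with $0<l<s$. The agreement to its left then extends over depth $s+l+o(1)$, while the difference to its right is at relative depth $s-l+o(1)$. So we only have to check that $s-l$ is less than the radius.

\smallskip
\emph{Step 1: $s\le39$.} Otherwise Lemma~\ref{l.guard}, applied to block $39$ of $Q$ and of $Q^T$, gives $\Delta>0$ and $\tilde\Delta>0$. This contradicts \eqref{e.cancel}.

\smallskip
\emph{Step 2: the differences occur near corresponding landmarks.} We have $w_j\asymp\tilde w_{\tilde\jmath}$, and corresponding landmarks have comparable weights. Hence there are two possibilities. Either $j$ and $\tilde\jmath$ stay at bounded distances from corresponding landmarks, or they lie in blocks with the same index $k$, at distances tending to infinity from all landmarks.

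In the second case each difference occurs deep inside a power of $\pi$ or of $\rho$, since $\pi^T$ and $\rho^T$ are cyclic permutations of $\pi$ and $\rho$. In all three blocks, the copies of $\pi$ and $\rho$ in these powers begin at even distances from the centre. By Lemmas~\ref{l.reg}(b) and~\ref{l.adm}, the difference decreases $Z_i$ at the beginning $i$ of an earlier copy. Thus $\Delta$ and $\tilde\Delta$ both have the sign $-(-1)^k$, contrary to \eqref{e.cancel}.

\smallskip
\emph{Step 3: passing to the limit.} We are left with a pair of corresponding landmarks in blocks of index $k$, where $1\le k\le39$. Let $\alpha$ and $\tilde\alpha$ be their types in $Q$ and $Q^T$. Move the origins of $\omega$ and $\omega^T$ to these landmarks and let $n\to\infty$. We obtain deviations of $\alpha$ and $\tilde\alpha$, of sizes $\delta$ and $\tilde\delta$. Their signs are those of $(-1)^k\Delta$ and $(-1)^k\tilde\Delta$, and \eqref{e.cancel} becomes
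\begin{equation}\label{e.limit}
r\,\delta=-\tilde\delta ,
\end{equation}
where $r$ is given by Lemma~\ref{l.ratio}. We go through the possible pairs of types, in either order.

\smallskip
\emph{The pairs $(O,O)$, $(J_1,J_1)$, $(J_1,J_2)$.} By Proposition~\ref{p.dev}, no quotient of an element of $\Dev^+$ for one type by an element of $\Dev^-$ for the other lies in $[0.996,1/0.996]$. So \eqref{e.limit} is impossible.

\smallskip
\emph{The pairs $(B,O)$, $(B,C)$, $(J_3,J_1)$.} Here block $k$ is $\bb$ in one of the two sequences. The deviation in that sequence cannot be negative. For $J_3$ this follows from $2\cdot0.11<1.9$. For $B$ it follows from Proposition~\ref{p.dev}, the closest comparisons being
$$
640.2<0.996\cdot643.2,\qquad 1.964<0.996\cdot2 .
$$
Therefore the deviation in the \emph{other} sequence is negative, and the corresponding number $\Delta$ or $\tilde\Delta$ has the sign $-(-1)^k$. Let $l$ be the index of the last high block before $k$ in that other sequence, and let $R$ be its radius. Table~\ref{tab.blocks} gives the following list.
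$$
\begin{array}{c|cccccc}
k&10&11&23&24&34&39\\ \hline
\text{other sequence}&Q^T&Q&Q^T&Q&Q^T&Q\\
l&5&10&16&23&29&34\\
R&5.5&10.5&7.5&7.5&10.5&5.5
\end{array}
$$
In every column $k-l$ is odd and less than $R$. By Lemma~\ref{l.guard} the sign in question is $-(-1)^l=(-1)^k$, a contradiction.

\smallskip
\emph{The pair $(C,O)$.} Comparing $\Dev^+(C)$ with $\Dev^-(O)$, we see that the deviation of $C$ must be negative. If $k\neq5$, then $l=k-5$ is positive, and block $l$ of the sequence containing this $\bc$ is high, with radius at least $5.5$. As before, Lemma~\ref{l.guard} gives a contradiction. If $k=5$, then $\alpha=O$, $\tilde\alpha=C$ and $0.996\le r\le0.997$. Since $0.997\cdot3037<3030$, Proposition~\ref{p.dev} shows that $r\Dev^+(O)$ and $\Dev^-(C)$ are disjoint. This contradicts \eqref{e.limit}.

\smallskip
By Table~\ref{tab.blocks} and Lemma~\ref{l.ratio}(a), no other pair of types occurs.
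\end{proof}

\subsection{Self-replication}

\begin{proposition}\label{p.gap}
For large $n$ we have $L\cap(\ell-\eps^{70},\ell+\eps^{70})=\{\ell\}$.
\end{proposition}

\begin{proof}
Let $\omega$ be as in Proposition~\ref{p.local}, with the orientation given there. We claim that $\omega^T$ agrees with $Q^T$ at all positive positions. Suppose instead that the first difference is at $j$ and has size $\tilde\Delta$. Its depth exceeds $69$.

Consider the blocks of $Q^T$ whose index $l\ge0$ satisfies $l\equiv0$ or $29\pmod{39}$ and $(-1)^l\tilde\Delta>0$. Depending on the sign of $\tilde\Delta$, these indices are
$$
0,\,68,\,78,\,146,\,156,\dots\qquad\text{or}\qquad 29,\,39,\,107,\,117,\dots.
$$
Take the last of these blocks whose centre precedes $j$. If its radius is $\infty$, the next index is larger by $68$. If its radius is $10.5$, the next index is larger by $10$. To the left of its centre, $\omega^T$ agrees with $Q^T$ over depth at least $69-o(1)$. So Lemma~\ref{l.guard} applies with $d'=68.5$, and with $d=68.25$ or $d=10.25$ respectively. It gives $(-1)^l\tilde\Delta<0$, and this contradiction proves the claim.

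If $\omega$ is periodic, the claim forces $\omega=Q$. Thus $\ell$ is the only Markov value of a periodic sequence in the interval. Since such values are dense in $L$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t.A}}
It remains to show that a sequence can leave $Q$ in the other direction. For $t<\nu$, let $\mathcal T_t$ be the set of one-sided sequences $\tau$ such that $m(\overline2\,\tau)<t$.

\begin{proposition}\label{p.exit}
Fix $t<\nu$. For large $n$ there is a finite word $W$ such that
$$
Y_0(Q)+[4;W,\tau]\in M\cap(\ell,\ell+\eps^{70})\qquad\text{for all }\tau\in\mathcal T_t .
$$
\end{proposition}

\begin{proof}
Block $71$ of $Q$ is $\bo$. Form $\omega$ from $Q$ by replacing the last two digits $44$ of this block, and everything after them, by $2^n\tau$, where $2^n$ denotes $n$ digits $2$. The sequence $\omega$ is regular, and $\lambda_0(\omega)$ has the stated form. The first difference is a $2$ in place of a $4$, at an odd position of depth $71.5+o(1)$. Its size $\Delta$ is positive, and
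$$
\lambda_0(\omega)-\ell\asymp\Delta=\eps^{71.5+o(1)} .
$$
We show that $\lambda_i(\omega)\le\lambda_0(\omega)$ for every $i$; the estimates are uniform in $\tau$.

At the centre of a block of negative index the value increases by at most $o(\Delta)$, by \eqref{e.effect}. At the centre of a block of positive odd index it decreases. The high blocks of even index $k$ with $0<k\le71$ have $k\in\{10,28,34,54,62\}$, and their radii satisfy $k+R\le69.5$. At their centres the increase is $\eps^{71.5-k+o(1)}$, which is smaller than $\ell-\lambda_i(Q)=\eps^{R+o(1)}$.

At all other positions before $\tau$ the value is less than $4.5278$, as in Lemma~\ref{l.heights}. Inside $\tau$ it is less than $t+o(1)$. Both bounds are below $\ell$ for large $n$.
\end{proof}

Take $t=3$ and $\tau=\overline2$. By Propositions~\ref{p.gap} and~\ref{p.exit}, for large $n$ the point $\ell$ is isolated in $L$ and the gap of $L$ to its right meets $M$. Moreover $\ell<\nu$ and $\ell\to\nu$. Since $M\setminus L\subset(-\infty,\nu)$ by \eqref{e.Freiman}, Theorem~\ref{t.A} is proved. \qed

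\section{The dimension of $M\setminus L$ near Hall's ray}\label{s.dim}

We now turn to the second main result.

\begin{theorem}\label{t.B}
For every $t$ with $4.5276\le t<\nu_F$,
$$
\dim_H\bigl((M\setminus L)\cap(t,\infty)\bigr)=D(c_F).
$$
\end{theorem}

By \eqref{e.Freiman} and the continuity of $D$ we have $D(c_F)=D(\nu)$. Both inequalities rest on the next lemma. The idea of inserting a good continuation between two given ones comes from \cite{MM} and \cite[\S3.2]{MMPV}. The point here is that in our range it always succeeds.

\begin{lemma}\label{l.branch}
Let $4.5276<r<4.528$. Suppose that $\omega$ and $\omega'$ have Markov values less than $r$, agree at all positions less than $j$, and differ at $j$. Then some sequence with Markov value less than $r$ agrees with them at all positions less than $j$ and ends with $\overline2$.
\end{lemma}

\begin{proof}
Say $\omega_j<\omega'_j$. If $\omega_j=3$, then $\omega'_j=4$ and $\omega_{j-1}\in\{3,4\}$. Define $\zeta$ by continuing the common part, from position $j$, with
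$$
\omega_j\,1\,\overline\rho\ \text{ if }\omega_j\le2,\qquad
\overline\rho\ \text{ if }\omega_{j-1}\omega_j=33,\qquad
44323\,\overline\pi\ \text{ if }\omega_{j-1}\omega_j=43 .
$$
Then $Z_j(\omega)\le Z_j(\zeta)\le Z_j(\omega')$. This follows from Lemma~\ref{l.reg}(b) for $\omega$ in the first two cases, and from Lemma~\ref{l.adm} for $\omega'$ at position $j-1$ in the third.

For $i\le j$, the value $\lambda_i$ is a monotone function of $Z_j$. Hence $\lambda_i(\zeta)\le\max\{m(\omega),m(\omega')\}<r$. Now cut $\zeta$ after many complete copies of $\rho$ or $\pi$, and append $\overline2$. The values at positions $i\le j$ change by a uniformly small amount. The new sequence is regular, and Lemma~\ref{l.reg}(c) bounds its values at positions $i>j$ by $4.5276$.
\end{proof}

We shall also splice sequences. If $\omega$ and $\omega'$ agree on $[-N,N]$, then the sequence with the left half of $\omega$ and the right half of $\omega'$ has Markov value at most $\max\{m(\omega),m(\omega')\}+2^{1-N}$.

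\subsection{Lower bound}
Let $0<\sigma<1$. By \cite[Lemma 2]{Mor}, there are $r<\nu$ and a finite set $\mathcal W$ of words with two properties. Every bi-infinite concatenation of words of $\mathcal W$ has Markov value less than $r$, and the set
$$
K(\mathcal W)=\{[0;W_1,W_2,\dots]:W_i\in\mathcal W\}
$$
has dimension greater than $(1-\sigma)D(\nu)$. We may assume that $r>4.5276$.

There are two concatenations with the same right half and different left halves. Lemma~\ref{l.branch}, applied to their reverses, gives a sequence $\overline2\,V\,W_1W_2\dots$ with Markov value less than $r$, where $V$ is a finite word and $W_i\in\mathcal W$. Fix $r'\in(r,\nu)$. By splicing, for large $k$ the set $\mathcal T_{r'}$ contains all sequences $VW_1\dots W_kW'_1W'_2\dots$ with $W'_i\in\mathcal W$.

Propositions~\ref{p.gap} and~\ref{p.exit} now show that, for large $n$, the set $(M\setminus L)\cap(t,\nu)$ contains the image of $K(\mathcal W)$ under a M\"obius map. Letting $\sigma\to0$, we obtain the lower bound.

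\subsection{Upper bound}
Say that $\omega$ is \emph{free} if for all $r>m(\omega)$ and all $N$ there is a sequence with Markov value less than $r$ which agrees with $\omega$ on $(-\infty,N]$ and ends with $\overline2$.

Suppose that $m(\omega)=\lambda_0(\omega)$ and that both $\omega$ and $\omega^T$ are free. Splicing gives sequences which begin and end with $\overline2$ and whose Markov values tend to $m(\omega)$. Repeating long central segments of them, we obtain periodic sequences with the same property. Hence $m(\omega)\in L$. (This is the argument of \cite[Lemma 3.4]{MMPV}.)

Consequently every point of $(M\setminus L)\cap(t,\infty)$ has the form $m(\omega)=Z_0(\omega)+Y_0(\omega)$, where $4.5276<m(\omega)<\nu$ and $\omega$ is not free. We claim that $Z_0(\omega)$ takes only countably many values on such sequences.

Let $r$ and $N$ witness that $\omega$ is not free; we may take $r<4.528$. Choose a rational $r'\in(m(\omega),r)$ and $N'\ge N$ with $r'+2^{1-N'}<r$. Suppose that $m(\omega')<r'$ and that $\omega'$ agrees with $\omega$ on $[-N',N']$. If their right halves were different, we could apply Lemma~\ref{l.branch} to $\omega$ and to the splice of $\omega$ with $\omega'$, contradicting the choice of $r$ and $N$. So the right half of $\omega$ is determined by $r'$ and the word $\omega_{-N'}\dots\omega_{N'}$, which proves the claim.

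Since $Y_0(\omega)\in K_\nu$, the set $(M\setminus L)\cap(t,\infty)$ is covered by countably many translates of $K_\nu$. Its dimension is therefore at most $D(\nu)$, and Theorem~\ref{t.B} is proved. \qed

\begin{remark}
In view of Yamada's interval quoted in the introduction, Theorem~\ref{t.B} remains true for $4.52173315\le t<\nu_F$.
\end{remark}

\section{Numerical estimates}\label{s.num}

We still have to prove Propositions~\ref{p.unique} and~\ref{p.dev}.

\subsection{Tails close to $x$ and $y$}
Since $[0;3,1,3,1,4]<0.26376$ and $[0;3,1,3,1,2]>0.26407$, a tail in $[0.26376,0.26407]$ begins with $31312$ or $31313$.

\begin{lemma}\label{l.tails}
Let $X=[0;a_1,a_2,\dots]$ be a tail of a sequence with Markov value at most $\nu$.
\begin{enumerate}
\item[(a)] If $X$ begins with $31313$, then
$$X-y\in[-4.2\cdot10^{-8},0]\cup[2.6\cdot10^{-7},2.64\cdot10^{-7}].$$
\item[(b)] If $X$ begins with $31312$, then
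$$x-X\in(-\infty,-2\cdot10^{-7}]\cup[0,1.83\cdot10^{-7}]\cup[3.03\cdot10^{-7},5.2\cdot10^{-5}].$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $a_6=4$, and with $z=[0;a_6,a_7,\dots]$,
$$
X-y=\frac{\eta-z}{(72+19\eta)(72+19z)} .
$$
If $a_7=4$, then $\eta\le z\le0.2363$ by Lemmas~\ref{l.reg} and~\ref{l.adm}. If $a_7=3$, both tails at $a_6$ exceed $0.26376$ and their sum is at most $\nu-4$. Hence $4.26376\le1/z\le4.26407$. These two ranges give the two intervals.

(b) We have $X\ge\theta$, so $x-X\le5.2\cdot10^{-5}$. Put
$$
g(Z)=x-[0;3,1,3,1,2,1,1,3,Z]=\frac{Z-3-\theta}{(1466+447\theta)(447Z+125)} .
$$
If $X$ begins with $313121133$, then $a_{10}\le3$ because $334$ is excluded. So $x-X=g(Z)$ with $3+\theta\le Z\le3+\theta_+$, and $g(3+\theta_+)<1.83\cdot10^{-7}$. Otherwise either $x-X\le g(2+\theta_+)<-2\cdot10^{-7}$, or $x-X\ge g(4.232)>3.03\cdot10^{-7}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.unique}}\label{ss.unique}
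By Lemmas~\ref{l.reg}(c),(d) and~\ref{l.adm}, up to reversal $\omega$ contains $44^*322$, $44^*321$ or $34^*3$. Let $X$ and $Y$ be the right and left tails at $0$, so that $X+Y=0.5278295\dots$.

\smallskip
\emph{The word $44^*322$.} Here $0.29205<X\le[0;3,2,2,\overline\rho]<0.293294$. If $Y$ begins with $44$, then $X+Y>0.528$. If it begins with $43$, then $X+Y<0.293294+0.234535=0.527829$. Both are impossible.

\smallskip
\emph{The word $44^*321$.} Here $X\ge[0;3,2,1,1,\overline\rho]>0.294908$. Write $Y=1/(4+z)$. If the tail $z$ does not begin with $321$, then $z\le[0;3,2,2,\overline\rho]$ and $\lambda_0\ge c_F$, which is false. So $z>0.294908$. Also $\lambda_{-1}\le\lambda_0$ gives $z\le X$. Thus
$$
X+\frac1{4+X}\le\nu-4\le X+\frac1{4.294908},
$$
and therefore $0.294995<X<0.295002$. This means that $X=[0;3,2,1,1,3+z']$ for a tail $z'\in(0.32,0.357)$. But every tail is at most $1/3.232<0.31$ or at least $1/(2+\theta_+)>0.358$.

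\smallskip
\emph{The word $34^*3$.} Both tails exceed $0.26376$, so both are less than $0.26407$. They cannot both begin with $31312$, because $2\theta>\nu-4$. They cannot both begin with $31313$, by Lemma~\ref{l.tails}(a). So, up to reversal, $X$ begins with $31312$ and $Y$ with $31313$. Since $x-X=Y-y$, and the two sets in Lemma~\ref{l.tails} meet only at $0$, we get $X=x$ and $Y=y$. That is, $\omega=C$. \qed

\subsection{Proof of Proposition~\ref{p.dev}}\label{ss.dev}
Let $\beta$ be a deviation of $\alpha$ at $j$, and write $Z'_i=Z_i(\beta)$. We evaluate \eqref{e.size} at a convenient position $i\le j$, using Table~\ref{tab.data}. Two observations are used repeatedly. The expression \eqref{e.size} is monotone in $Z'_i$, so among deviations of the same sign, an earlier one has a larger $|\Delta|$. Also, a deviation inside a periodic end of $\alpha$ decreases $Z$ at the beginning of any earlier copy of $\rho$ or $\pi$ in that end, by Lemmas~\ref{l.reg}(b) and~\ref{l.adm}.

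\begin{table}[ht]
\begin{tabular}{|c|r|l|l|l|}
\hline
$\alpha$ & $i$ & $Z_i(\alpha)$ & $Y_i(\alpha)$ & $w_i$\\
\hline
$O$ & $-1$ & $3.234530\dots$ & $0.790089\dots$ & $16.1603\dots$\\
$O$ & $-5$ & $3.790085\dots$ & $0.236058\dots$ & $6578.71\dots$\\
$C$ & $-1$ & $3.234522\dots$ & $0.790089\dots$ & $16.1608\dots$\\
$C$ & $-5$ & $3.790085\dots$ & $0.236058\dots$ & $6578.91\dots$\\
$B$ & $0$ & $4.263846\dots$ & $0.263983\dots$ & $1$\\
$B$ & $-5$ & $2.790085\dots$ & $0.565679\dots$ & $5483.15\dots$\\
\hline
$J_1$ & $0$ & $4.291283\dots$ & $0.236058\dots$ & $1$\\
$J_1$ & $-1$ & $4.233030\dots$ & $0.236237\dots$ & $18.1788\dots$\\
$J_1$ & $-3$ & $4.236058\dots$ & $0.291283\dots$ & $5921.58\dots$\\
$J_2$ & $0$ & $4.291283\dots$ & $0.236165\dots$ & $1$\\
$J_2$ & $-2$ & $4.236237\dots$ & $0.267649\dots$ & $328.254\dots$\\
$J_2$ & $-3$ & $3.236058\dots$ & $0.736230\dots$ & $5195.47\dots$\\
$J_3$ & $0$ & $3.736230\dots$ & $0.236058\dots$ & $1$\\
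\hline
\end{tabular}
\medskip
\caption{The data entering formula \eqref{e.size}.}\label{tab.data}
\end{table}

\subsubsection{The sequences $O$ and $C$, with $j\le0$}
Deviations with $j\le-5$ are negative. The smallest of them have $j=-5$ and $Z'_{-5}\ge4.232$, which gives $|\Delta|>650$.

By regularity there is no deviation at $0$, and those with $-4\le j\le-1$ are positive. The smallest of these have $j=-1$ and $Z'_{-1}\le2+\theta_+$, which gives $\Delta>2$. All of them satisfy $Z'_{-5}\ge[3;2,3,\overline\pi]=3.433084\dots$, by Lemma~\ref{l.adm} at position $-8$. Hence
$$
\Delta\le6578.92\cdot\frac{3.790086-3.433084}{3.433084+0.236058}<640.2 .
$$

\subsubsection{The sequences $O$ and $C$, with $j\ge1$}
Let $X$ be the right tail of $\beta$ at $0$. The left tail is $y$, so $X\le x$. By Lemma~\ref{l.reg}(d) at position $-3$ we have $\beta_1\ne4$, so $X>0.26376$ and Lemma~\ref{l.tails} applies. The denominator in \eqref{e.size} at $i=0$ lies in $[4.5276,4.5279]$.

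For $O$ the numerator is $X-y$. It belongs to the set in Lemma~\ref{l.tails}(a), or to
$$[\theta-y,x-y]\subset[8.5\cdot10^{-5},1.375\cdot10^{-4}].$$
For $C$ the numerator is $-(x-X)<0$. Since $x-y=1.37492\ldots\cdot10^{-4}$, we have
$$
x-X\in(0,1.83\cdot10^{-7}]\cup[3.03\cdot10^{-7},5.2\cdot10^{-5}]\cup[1.3722\cdot10^{-4},1.3754\cdot10^{-4}].
$$
Division gives the remaining intervals listed for $O$ and $C$.

\subsubsection{Negative deviations of $B$}
Suppose that $j\ge1$. If $\beta_1=3$, then Lemma~\ref{l.tails}(a) gives $|\Delta|\le10^{-8}$. If $\beta_1=4$, then $Z'_0\le4.2363$ and $|\Delta|>0.006$. For every $j\ge0$ we have $Z'_0\ge1+\theta$, so $|\Delta|<1.964$.

A negative deviation with $-4\le j\le-1$ would contain $14$. One with $j=-5$ has $\beta_{-5}=3$. This digit cannot be followed by $43$, since that gives $\lambda_{-4}>4+0.28+0.26$. Therefore $Z'_{-5}\ge3.236055$, and all negative deviations with $j\le-5$ satisfy
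$$
|\Delta|\ge5483.15\cdot\frac{3.236055-2.790086}{3.236055+0.565680}>643.2 .
$$

\subsubsection{The sequences $J_1$, $J_2$, $J_3$}
If $j\ge0$, then $Z'_0>3.37$. For negative deviations this gives $|\Delta|\le0.26$ in $J_1$ and $J_2$, and $|\Delta|\le0.11$ in $J_3$. The sequences $J_1$ and $J_2$ read $\overline\pi$ from position $-2$, so they have no positive deviations with $j\ge0$.

Let $j<0$. In $J_1$ and $J_3$ there is no deviation at $-2$, because $2343$ is excluded, and all the others are positive. In $J_1$, for $j=-1$ we have $3.37<Z'_{-1}\le3+\theta_+$, so $1.9<\Delta<4.4$. For $j\le-3$ the smallest deviations have $Z'_{-3}\le3+\theta_+$, so $\Delta>645$.

In $J_2$ there is no deviation at $-1$, since it would give $\lambda_{-2}>4+0.2676+0.2637>\nu$. Deviations at $-2$ are negative and have $1+\theta\le Z'_{-2}\le3+\theta_+$, so $35<|\Delta|<638$. Those with $j\le-3$ are positive, and the smallest have $Z'_{-3}\le2+\theta_+$, so $\Delta>655$. \qed

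\section{Further comments and questions}\label{s.open}

\subsection{The dimension of the whole difference set}
Theorem~\ref{t.B} gives $\dim_H(M\setminus L)\ge D(c_F)$. We expect equality, but we have not proved it. The upper bound would follow from a version of Lemma~\ref{l.branch} for smaller $r$, in which exceptions are allowed as long as they form a set of continuations of dimension zero. In \cite[\S3]{MMPV} such exceptional sets are bounded in dimension by small positive constants.

\subsection{The range between $3.95$ and $4.52$}
Berstein's conjecture $[4.1,4.52]\subset L$ (see \cite{EMM,Y}) would imply that the spectra coincide on that interval. Gaps of $M$ have been found just below it, near $4.08$ \cite{EMM}. Our construction uses only the sequence at one endpoint of a gap and finitely many inequalities like those of Proposition~\ref{p.dev}. It would be interesting to know whether these gaps, too, are accumulated by points of $M\setminus L$.

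\end{document}
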